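\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gap}{gap}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mat}[1]{\begin{bmatrix}#1\end{bmatrix}}

\title{Undecidability of the Anosov condition in $\SL(3,\Q)$}
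\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether a representation of a free group into $\SL(3,\Q)$ is Anosov.
The free group is fixed, and the problem stays undecidable among Zariski dense quasi-isometric embeddings with purely loxodromic image.
The dimension is optimal.
As a result, there is no computable bound on the word length needed to certify an Anosov subgroup of $\SL(3,\R)$.
\end{abstract}

\keywords{Anosov subgroups, discrete subgroups of Lie groups, dominated splittings, undecidability, Collatz maps}

\maketitle

\section{Introduction}

Few geometric properties of a matrix group can be read off from its generators.
Discreteness can be decided for two-generator subgroups of $\SL(2,\R)$ \cite{GM91}, but in $\SL(2,\C)$ it is undecidable in the Blum--Shub--Smale model \cite{Kap16}; see \cite{Kap23} for a survey.
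The \emph{Anosov} condition looks more promising, because a finite computation confirms it whenever it holds.
We ask whether its failure can be detected too.

\emph{Anosov subgroups} \cite{Lab06,GW12} are the higher rank counterpart of convex cocompact groups, and they can be defined by the linear growth of a singular value gap \cite{KLP17,KLP18,BPS19}.
From their local-to-global principle, Kapovich--Leeb--Porti \cite{KLP25} derived an algorithm that halts precisely on Anosov input.
Riestenberg made it explicit \cite{Rie25}, and then found criteria efficient enough to treat a surface group in $\SL(3,\R)$ using words of length $8$ \cite{Rie24}.
None of these procedures tells the user when to give up.
A computable bound on the required word length would turn them into decision procedures.

\medskip

We show that no decision procedure exists, even for $3\times3$ rational matrices.
Our main result, Theorem \ref{thm:main}, gives a finitely generated free group $F$ and a computable family of representations
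$$\rho_N\colon F\to\SL(3,\Z[1/30])$$
such that $\rho_N$ is Anosov if and only if a fixed universal machine halts on the input $N$.
Only one generator depends on $N$.
Every $\rho_N$ is a quasi-isometric embedding, with constants independent of $N$, and its image is Zariski dense and purely loxodromic.
So the difficulty does not come from discreteness, faithfulness or distortion, and no single group element reveals it.
In $\SL(2,\Q)$ the Anosov condition is decidable, so we obtain the exact dimension at which decidability is lost (Corollary \ref{cor:dimension}).
We also find a fixed Anosov subgroup of $\SL(3,\Q)$ for which one cannot decide whether a rational line meets the limit set (Corollary \ref{cor:limit set}).

\medskip

The approach uses the saddle point of a loxodromic element acting on $\R\mathbb P^2$.
We store an integer as the time that an orbit spends near such a saddle.
Six polynomial identities (Lemma \ref{lem:passages}) multiply this time by a rational number, and the combinatorics of the free group tests its residue.
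This simulates a generalized Collatz map in the sense of Conway \cite{Con72}.
The orbit starts at the attracting point of the variable generator.
If the computation goes on forever, that point lies on a limit line belonging to a different boundary point, which an Anosov representation does not allow.
Such a loss of transversality is a heteroclinic connection, of the kind that Avila--Bochi--Yoccoz \cite{ABY10} found on the boundary of uniform hyperbolicity for $\SL(2,\R)$ cocycles.

Most of the work lies in the converse.
When the machine halts we must control all reduced words, including those that follow the computation for a long time and then turn back, and we have no bound on the halting time.
Proposition \ref{prop:blocks} does this by a ping-pong argument whose cones are independent of the input.

\medskip

Several other problems about matrix groups are known to be undecidable, among them the stabilizer problem \cite{BK24} and free generation \cite{YZ26}.
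The latter result rests on Kazachkov's encoding of Conway's maps in a right-angled Artin group \cite{Kaz26}.
Quasiconvexity is undecidable in suitable hyperbolic groups \cite{BW01}, and cubulated hyperbolic groups have Anosov representations \cite{DFWZ23}.
Together these suggest a route, through distorted subgroups, to undecidability of the Anosov condition in large dimension.
That route is closed in $\SL(3,\R)$, whose torsion-free Anosov subgroups are free groups or surface groups \cite{CT20}.
Non-Anosov quasi-isometric embeddings of free groups into $\SL(3,\R)$ were studied by Carvajales--Lessa--Potrie \cite{CLP25}.
The closest precedent we know for Corollary \ref{cor:limit set} is Dube's theorem \cite{Dub93} on self-affine sets meeting a line segment, which concerns semigroups and has the maps as part of the input.

The rank of $F$ is large, and we have not tried to estimate it.
Our method does not settle the case of two generators, of closed surface groups, of $\SL(3,\Z)$, or of algebraic matrices in $\SL(2,\C)$.

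\section{Reminders on singular values and machines}

\subsection{Singular value gaps}

We use Euclidean norms and write $\sigma_1\ge\dots\ge\sigma_d$ for singular values. Set
$$\gap(A)=\frac{\sigma_1(A)}{\sigma_2(A)}=\frac{\norm A^2}{\norm{\wedge^2A}} .$$
A representation $\rho$ of a finitely generated group into $\SL(d,\R)$ is \emph{projective Anosov} if and only if there are $c_1>0$ and $c_2\geq 0$ with
$$\log\gap(\rho(\gamma))\ge c_1|\gamma|-c_2\quad\text{for all }\gamma,$$
where $|\gamma|$ is word length \cite{KLP17,KLP18,BPS19}.
It is \emph{Borel Anosov} if the same holds for every ratio $\sigma_i/\sigma_{i+1}$.
For $d\le3$ the two notions agree, as one sees by passing to inverses, and we just say \emph{Anosov}.
The representation is a \emph{quasi-isometric embedding} if the inequality holds with $\norm{\rho(\gamma)}$ in place of the gap.
A matrix is \emph{loxodromic} if its eigenvalues have distinct moduli.

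\subsection{Contraction of cones}

The next lemma is a standard use of Birkhoff's theorem; compare \cite{BG09}.

\begin{lemma}[Nested cones give a gap]\label{lem:cones}
Fix finitely many pairs $(\cC,\cC')$ of closed, pointed, convex cones in $\R^3$ with nonempty interior, such that $\cC'\setminus\{0\}$ lies in the interior of $\cC$.
There are $\tau<1$ and $C>0$ with the following property.
If $(\cC_i,\cC_i')$, $0\le i\le b$, are among these pairs and $A_i\in\GL(3,\R)$ satisfy $A_i\cC_{i-1}\subset\cC_i'$, then $\gap(A_b\cdots A_1)\ge C^{-1}\tau^{-b}$.
\end{lemma}

\begin{proof}
Each $\cC'$ has finite diameter in the Hilbert metric of $\cC$.
By \cite{Bir57}, the $A_i$ contract Hilbert metrics by a uniform factor $\tau<1$.
The product $A$ therefore maps $\cC_0$ to a subset of $\cC_b'$ of angular diameter $O(\tau^b)$.
For a fixed basis $u_1,u_2,u_3$ in $\cC_0$ this gives $\norm{Au_i\wedge Au_j}=O(\tau^b)\norm A^2$, and hence $\norm{\wedge^2A}=O(\tau^b)\norm A^2$.
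\end{proof}

\subsection{Collatz maps}\label{sec:collatz}

We need Conway's encoding of computation \cite{Con72} in an injective form.
To obtain it we record the history of the computation, following Bennett \cite{Ben73} and Morita \cite{Mor96}.

\begin{lemma}[A universal Collatz map]\label{lem:collatz}
Let $\lambda_0>1$.
There are an integer $M$, a nonzero residue $n_*\in\Z/M$, and a finite family of triples $(\cA_\iota,\cA'_\iota,\lambda_\iota)$, where $\cA_\iota,\cA'_\iota$ are nonempty sets of nonzero residues modulo $M$ and $\lambda_\iota>\lambda_0$ is rational, such that:
\begin{enumerate}
\item The $\cA_\iota$ are pairwise disjoint. The $\cA'_\iota$ are pairwise disjoint and do not contain $n_*$.
\item If a positive integer $N$ has residue in $\cA_\iota$, then $\phi(N):=\lambda_\iota N$ is an integer with residue in $\cA'_\iota$.
\item Call a positive integer with residue $n_*$ an \emph{input}. The set $\cH$ of inputs whose orbit under the partial map $\phi$ is finite is a complete recursively enumerable set.
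\end{enumerate}
\end{lemma}

\begin{proof}
A counter machine has finitely many states and finitely many counters with values in $\Z_{\ge0}$.
An instruction has a source state and a target state, may require certain counters to be zero or positive, and changes each counter by $0$ or $\pm1$.
It lowers only counters that it requires to be positive.
By \cite{Min67} there is a deterministic machine for which the set of $n\ge1$ such that it halts when started with counters $(n,0,\dots,0)$ is complete recursively enumerable.
After inserting idle instructions, we may assume that the initial state is never a target and that each state is the target of at most two instructions.

Add counters $\mathsf h,\mathsf w$, initially zero.
Whenever two instructions have the same target $\mathsf q$, redirect them to new states $\mathsf e_0,\mathsf e_1$, and add new states $\mathsf l_0,\mathsf l_1,\mathsf k$ with the instructions
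$$\begin{array}{ll@{\qquad}ll}
\mathsf e_i\to\mathsf l_i & \text{if }\mathsf w=0, &
\mathsf l_0\to\mathsf k & \text{if }\mathsf h=0,\\
\mathsf l_1\to\mathsf l_0 & \text{raise }\mathsf w, &
\mathsf k\to\mathsf k & \text{if }\mathsf w>0,\text{ lower }\mathsf w\text{ and raise }\mathsf h,\\
\mathsf l_0\to\mathsf l_1 & \text{if }\mathsf h>0,\text{ lower }\mathsf h\text{ and raise }\mathsf w, &
\mathsf k\to\mathsf q & \text{if }\mathsf w=0 .
\end{array}$$
Entering at $\mathsf e_i$ with $\mathsf w=0$, this routine replaces $\mathsf h$ by $2\mathsf h+i$ and arrives at $\mathsf q$ with $\mathsf w=0$.
So halting is unaffected.
Now any two instructions with a common target are distinguished by a counter that is zero after one of them and positive after the other.

Assign distinct primes $\pi_1,\dots,\pi_m$ to the counters.
Label the states by distinct nonzero residues modulo a further prime $\pi_0$, giving the initial state the label $1$, and put $M=\pi_0\cdots\pi_m$.
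An integer $N$ encodes the configuration whose state is $N\bmod\pi_0$ and whose counters are the valuations of $N$ at $\pi_1,\dots,\pi_m$.
For an instruction $\iota$, let $\cA_\iota$ consist of the residues at which it applies.
Let $\cA'_\iota$ consist of the residues having its target state and, if that target is shared, the zero or positive value of the distinguishing counter that $\iota$ produces.
If $\iota$ changes the counters by $\Delta_i$, put $\lambda_\iota=t\prod_i\pi_i^{\Delta_i}$.
Here $t$ is a large integer prime to $M$, chosen so that multiplication by $\lambda_\iota$ takes the source state to the target state modulo $\pi_0$.
Finally take $n_*\equiv0\pmod{\pi_1}$ and $n_*\equiv1\pmod{M/\pi_1}$.
The inputs then encode exactly the initial configurations with $n\geq1$.
\end{proof}

\section{Passages past a saddle}

Write vectors of $\R^3$ as $(x,y,z)$, with standard basis $e_1,e_2,e_3$.
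A matrix $\Diag(B^r,1,B^{-s})$ with $B>1$ and $r,s>0$ has a saddle at $[e_2]$.
Its powers carry a point with $x$ small and $y\approx1$ past the saddle, and the exponent needed to reach $x\approx1$ measures $\log|x|$.
In this section we chain six such passages together.

\subsection{Six identities}

Let $p,q,p',q'$ be nonzero numbers, set
$$T=pq,\qquad S=pq^2,\qquad R=p^2q^3=TS,\qquad P=p^3q^5=SR,$$
and assume that $p'q'=P$. Define vectors $v_j$ and diagonal matrices $D_j$ by
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|l}
j & v_j & D_j\\ \hline
1 & (q-T-qT,\ \ 1+T,\ \ 1-2q+2qT) & \Diag(q^{-1},1,p)\\
2 & (p+T^2,\ \ 1+T,\ \ p-4T+3T^2) & \Diag(p^{-1},1,q)\\
3 & (T-R,\ \ 1+\frac12S+\frac12R,\ \ 1+\frac23T+\frac13R) & \Diag(T^{-1},1,S)\\
4 & (R+P,\ \ 1+2S-P,\ \ 1+R+\frac23P) & \Diag(R^{-1},1,S)\\
5 & (S+2P+SP,\ \ 1+P,\ \ S+\frac13SP) & \Diag(S^{-1},1,T)\\
6 & (R+\frac23RP,\ \ 1+P,\ \ R-RP) & \Diag(R^{-1},1,q'/R)
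\end{array}$$
Let $v_7$ be $v_1$ with $(p',q')$ in place of $(p,q)$.
The passages are connected by the following constant matrices.
\begingroup\allowdisplaybreaks
\begin{align*}
g_1&=\frac12\mat{-1&1&1\\0&2&0\\1&-1&3}, &
g_1^{-1}&=\frac12\mat{-3&2&1\\0&2&0\\1&0&1},\\
g_2&=\frac1{18}\mat{-24&24&-6\\21&-3&3\\8&10&2}, &
g_2^{-1}&=\frac13\mat{2&6&-3\\1&0&3\\-13&-24&24},\\
g_3&=\frac13\mat{6&-6&9\\-9&12&-9\\5&-2&6}, &
g_3^{-1}&=\frac1{12}\mat{-18&-6&18\\-3&3&9\\14&6&-6},\\
g_4&=\frac12\mat{1&-1&3\\4&-2&0\\-1&1&1}, &
g_4^{-1}&=\frac12\mat{-1&2&3\\-2&2&6\\1&0&1},\\
g_5&=\frac12\mat{-1&1&4\\0&2&0\\4&-4&-6}, &
g_5^{-1}&=\frac15\mat{6&5&4\\0&5&0\\4&0&1},\\
g_6&=\mat{3&-3&1\\0&1&0\\3&-2&-2}, &
g_6^{-1}&=\frac19\mat{2&8&1\\0&9&0\\3&3&-3}.
\end{align*}
\endgroup

\begin{lemma}[Six passages]\label{lem:passages}
For $1\le j\le6$ we have $g_jD_jv_j=v_{j+1}$.
\end{lemma}

\begin{proof}
The vectors $D_jv_j$ are
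\begin{align*}
D_1v_1&=(1-p-T,\ 1+T,\ p-2T+2T^2), &
D_4v_4&=(1+S,\ 1+2S-P,\ S+P+\tfrac23SP),\\
D_2v_2&=(1+S,\ 1+T,\ T-4S+3R), &
D_5v_5&=(1+2R+P,\ 1+P,\ R+\tfrac13RP),\\
D_3v_3&=(1-S,\ 1+\tfrac12S+\tfrac12R,\ S+\tfrac23R+\tfrac13P), &
D_6v_6&=(1+\tfrac23P,\ 1+P,\ q'-q'P).
\end{align*}
Multiply by $g_j$ and compare coefficients.
\end{proof}

We call the indices $j=2,5,6$ \emph{degenerate}.
As $p,q\to0$, the vector $v_j$ tends to the saddle $e_2$ if $j$ is degenerate, and to $(0,1,1)$ otherwise.

\subsection{Transversality of the connecting matrices}

Put $W=\{\frac1{10},\frac2{10},\dots,\frac9{10}\}$ and $g_0=g_6$.

\begin{lemma}[Rows of the connecting matrices]\label{lem:rows}
Let $\ell$ be the first or third row of $g_{j-1}^{-1}$ or of $g_j$, viewed as a linear form.
\begin{enumerate}
\item The form $\ell$ is nonzero at $e_1$, at $e_3$, and at $(0,1,w)$ for all $w\in W$.
\item If $j$ is degenerate, then $\ell(0,1,1)\ne0$.
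\item We have $\ell(e_2)\ne0$ unless $j$ is degenerate and $\ell$ is the third row of $g_{j-1}^{-1}$.
In that case $g_{j-1}^{-1}e_2=(1,1,0)$, and $\ell=(\frac12,0,\frac12)$ for $j=2,5$, while $\ell=(\frac45,0,\frac15)$ for $j=6$.
\end{enumerate}
Moreover, the product of the upper left entries of $g_1,\dots,g_6$ is $-1$.
\end{lemma}

\begin{proof}
All corner entries of the twelve matrices are nonzero.
For the first and third rows respectively, the solution $w$ of $\ell(0,1,w)=0$ is as follows.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccc}
j&1&2&3&4&5&6\\ \hline
g_{j-1}^{-1}&-8,\ 1&-2,\ 0&2,\ 1&\frac13,\ 1&-\frac23,\ 0&-\frac54,\ 0\\
g_j&-1,\ \frac13&4,\ -5&\frac23,\ \frac13&\frac13,\ -1&-\frac14,\ -\frac23&3,\ -1
\end{array}$$
This gives (1)--(3). The upper left entries are $-\frac12,-\frac43,2,\frac12,-\frac12,3$.
\end{proof}

\begin{remark}
The free choice of $q'$ in the last passage is what allows arbitrary rational multipliers.
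The single identity $\Diag(t^{-1},1,t^s)(t,1,t)=(1,1,t^{1+s})$ would offer the same freedom, but then every passage would be degenerate.
A word could retreat from one saddle to the previous one again and again, and we would lose control of it.
The nondegenerate passages stop every such retreat after at most two moves.
\end{remark}

\section{A graph of matrices}\label{sec:graph}

\subsection{Exponents}

As $\nu$ ranges over $(\frac23,1)$, the number $3+2\nu$ ranges over $(\frac{13}3,5)$.
The intervals $\bigl(\frac92(\frac{13}3)^{k-1},\frac92\,5^{k-1}\bigr)$ for $k=3,6,9,\dots$ cover a half-line.
Fix the data of Lemma \ref{lem:collatz} with $\lambda_0$ in this half-line.
For each $\iota$ we can then choose $k=k_\iota$ divisible by $3$, and rational numbers $\nu_1,\dots,\nu_k\in(\frac23,1)$, with
$$\nu_1=\tfrac34,\qquad\lambda_\iota=\prod_{i=1}^k(3+2\nu_i).$$
Put $\nu_{k+1}=\frac34$.
Let $U_1$ be a positive integer independent of $\iota$, and set $U_{i+1}=(3+2\nu_i)U_i$.
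Given $B>1$ and a positive integer $N$, define
$$p_i=B^{-(1-\nu_i)U_iN},\qquad q_i=B^{-\nu_iU_iN}.$$
Then $p_{i+1}q_{i+1}=p_i^3q_i^5$, so Lemma \ref{lem:passages} applies to $(p,q,p',q')=(p_i,q_i,p_{i+1},q_{i+1})$.
The pair $(p_{k+1},q_{k+1})$ is the pair $(p_1,q_1)$ belonging to $\lambda_\iota N$.
Also $q_{i+1}/(p_i^2q_i^3)$ is a negative power of $B$, because $\nu_{i+1}(3+2\nu_i)>2+\nu_i$.

We say that the \emph{level} $l=6(i-1)+j$, where $1\le i\le k$ and $1\le j\le6$, has \emph{type} $j$.
The matrix $D_j$ at this level can be written as
\begin{equation}\label{eq:a}
D_j=a_{\iota,l}^{\,n},\qquad a_{\iota,l}=\Diag(B^r,1,B^{-s}),\qquad
n=\begin{cases}N&\text{if }l<6k,\\ \lambda_\iota N&\text{if }l=6k,\end{cases}
\end{equation}
where $r,s$ are positive rational multiples of $U_1$ that do not depend on $N$ or $B$.
Choose $U_1$ so that all the numbers $r$, $s$, $\nu_iU_i$ and $(1-\nu_i)U_i$ are integers.
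For $l=1,2$ the matrix $a_{\iota,l}$ is independent of $\iota$.

From now on $B=\epsilon^{-2}$, where $\epsilon$ is a negative power of $8$.
The constants in $O(\cdot)$, $\lesssim$ and $\asymp$ may depend on the choices made so far and on the number $\delta$ of \S\ref{sec:cones}.
They never depend on $\epsilon$, on the input, or on the path under consideration.
We take $\epsilon$ small enough for the finitely many estimates below, and then keep it fixed.
One nonzero vector is \emph{near} another if the lines they span make an angle $O(\epsilon)$.
A vector $v=(x,y,z)$ is \emph{balanced} if
$$\mu(v):=\min\{|x|,|z|\}\gtrsim\norm v .$$

\subsection{The graph}

For each $\iota$ and each level $1\le l\le6k_\iota$, take a \emph{cycle} with vertex set $\Z/M$ and edges $t\to t+1$ labelled $a_{\iota,l}$.
The cycles of levels $1$ and $2$ are shared by all $\iota$.
Join the cycle of level $l$ and type $j$ to the next one, reading level $6k_\iota+1$ as level $1$, by oriented \emph{bridges} labelled $g_j$:
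\begin{itemize}
\item if $l$ is odd, by a single bridge from $0$ to $0$ (shared by all $\iota$ when $l=1$);
\item if $l<6k_\iota$ is even, by a bridge from $t$ to $-t$ for each $t\in\cA_\iota$;
\item if $l=6k_\iota$, by a bridge from $t$ to $-t$ for each $t\in\cA'_\iota$.
\end{itemize}
Finally attach a \emph{loop} at the vertex $o=-n_*$ of level $1$.
Call the resulting finite connected graph $\cG$.
The endpoints of the bridges and of the loop are its \emph{ports}.
By Lemma \ref{lem:collatz}(1), and because all the residues used there are nonzero, each port belongs to just one bridge or loop.

The label of the loop depends on an input $N$. Let
$$v^{(0)}=v_1(p_1,q_1)=(0,1,1)+O(B^{-1}),\qquad f_2=(1,0,-2),\qquad f_3=(1,-2,2).$$
The form $2x+2y+z$ vanishes at $f_2$ and $f_3$ and equals $3$ at $v^{(0)}$, so $\det(v^{(0)},f_2,f_3)=-6$.
We label the loop by the matrix $c=c_N\in\GL(3,\Z[1/6])$ defined by
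$$cv^{(0)}=Bv^{(0)},\qquad c(v^{(0)}+\epsilon f_2)=v^{(0)}+\epsilon f_2,\qquad cf_3=B^{-4}f_3 .$$
The matrices $c_N$ converge in $\GL(3,\R)$ as $N\to\infty$.
If $u=\xi v^{(0)}+\upsilon f_2+\omega f_3$, then
\begin{equation}\label{eq:c}
c^mu=\bigl(B^m(\xi-\upsilon/\epsilon)+\upsilon/\epsilon\bigr)v^{(0)}+\upsilon f_2+B^{-4m}\omega f_3 .
\end{equation}
As linear forms in $u$, the last two coordinates satisfy
\begin{equation}\label{eq:forms}
6\upsilon=(4,1,-1)+O(\epsilon),\qquad6\omega=(2,-1,1)+O(\epsilon).
\end{equation}

\subsection{The representations}

The \emph{matrix} of a path is the product of the labels of its edges, with the first edge on the right and with inverses for edges traversed backwards.
Let $F=\pi_1(\cG,o)$, with paths composed in the same order.
The determinant of the matrix of a closed path is the cube of a unit of $\Z[1/30]$.
Indeed, $B$ is a cube, and a closed path winds an integral number of times around the levels modulo $18$, so the exponent sum of each $g_j$ is divisible by $3$.
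Dividing the matrix by the real cube root of its determinant defines
$$\rho_N\colon F\to\SL(3,\Z[1/30]).$$
The loop is a member of a free basis of $F$ whose other members avoid the loop and have images independent of $N$.

\subsection{The computation path}

Fix an input $N$.
The \emph{computation path} starts at $o$ and goes forward along the cycle for $N$ edges, reaching the vertex $0$.
It crosses the bridge there and goes forward for $N$ edges at level $2$.
If $\phi(N)$ is undefined, it stops at a vertex that is not a port.
Otherwise $N\bmod M$ lies in a unique $\cA_\iota$.
The path then continues through the levels belonging to $\iota$, going forward on each cycle for the number $n$ of edges given in \eqref{eq:a} and crossing the bridge it finds there.
It returns to level $1$ at the vertex $-\phi(N)$, and repeats with $\phi(N)$ in place of $N$.
Thus the computation path is finite if and only if $N\in\cH$.

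Let $n_0,n_1,\dots$ be the lengths of its successive segments in cycles, and let $b_0,b_1,\dots$ be their matrices.
Let $h_J$ be the matrix of the first $J$ segments together with the bridges that follow them, and set
$$v^{(J)}=h_Jv^{(0)},\qquad\Lambda_J=\norm{b_0}\cdots\norm{b_{J-1}} .$$
Each $\Lambda_J$ is an integral power of $B$.
By Lemma \ref{lem:passages}, $v^{(J)}$ is the vector $v_j$ of the current level.
Its coordinates therefore satisfy
\begin{equation}\label{eq:true}
x=\frac{1+O(\epsilon)}{\norm{b_J}},\qquad y=1+O(\epsilon),\qquad
z=\begin{cases}x\,(1+O(\epsilon))&\text{if the type is degenerate},\\1+O(\epsilon)&\text{otherwise.}\end{cases}
\end{equation}
So $v^{(0)}$ stays bounded along the computation path.
Other vectors grow, and we need their rate up to a constant that does not deteriorate with time.

\begin{lemma}[Growth of errors]\label{lem:errors}
If $\eta$ is near $f_2$ or $f_3$, then every $h_J\eta$ is balanced and $\norm{h_J\eta}\asymp\Lambda_J\norm\eta$.
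\end{lemma}

\begin{proof}
If the first coordinate $x$ of a vector $v$ satisfies $|x|\ge\norm v/10$, then
$$g_jb_iv=x\norm{b_i}\bigl(g_je_1+O(B^{-n_i})\bigr).$$
The vectors $f_2$, $f_3$ and $g_je_1$ have nonzero third coordinate, and first coordinate at least a fifth of their norm in absolute value.
So the formula applies inductively, and each $h_J\eta$ is balanced.
The $i$th segment and the following bridge multiply the first coordinate by $(g_j)_{11}\norm{b_i}(1+O(B^{-n_i}))$.
By Lemma \ref{lem:rows}, the partial products of the entries $(g_j)_{11}$ take finitely many values.
Since $\phi(N)>N$, each integer occurs boundedly often among the $n_i$, and so $\sum_iB^{-n_i}=O(B^{-1})$.
The claim follows.
\end{proof}

\section{Returning to cones}

\subsection{Cones at the ports}\label{sec:cones}

We attach two independent linear forms $\ell,\ell'$ to each port $\mathsf p$.
If $\mathsf p\ne o$, they are the first and third rows of the matrix of the bridge traversed away from $\mathsf p$.
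If $\mathsf p=o$, they are $(4,1,-1)$ and $(2,-1,1)$.
Set
$$\Omega_{\mathsf p}(\delta)=\{u\ne0:\ |\ell(u)|\ge\delta\norm u\text{ and }|\ell'(u)|\ge\delta\norm u\}.$$
With the origin added, this is a union of four closed, pointed, convex cones, according to the signs of $\ell$ and $\ell'$.

A port is \emph{singular} if it is the terminal endpoint of a bridge and lies on a cycle of degenerate type.
The \emph{safe points} of a port are:
\begin{itemize}
\item $e_1$, $e_3$, and $(0,1,w)$ for $w\in W$;
\item $e_2$, if the port is not singular;
\item $(0,1,1)$, if the port lies on a cycle of degenerate type.
\end{itemize}
Neither form of a port vanishes at any of its safe points.
This is Lemma \ref{lem:rows} for $\mathsf p\neq o$, and is immediate for $\mathsf p=o$.
Fix $\delta>0$ so small that, for every port, the safe points lie in $\Omega_{\mathsf p}(3\delta)$ and the four cones of that set have nonempty interior.
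For small $\epsilon$, every vector near a safe point then lies in $\Omega_{\mathsf p}(2\delta)$.

\subsection{Blocks}

A \emph{crossing} is a bridge, traversed in either direction, or a nonzero power of the loop.
A \emph{run} is a nontrivial reduced path within one cycle, from a port to a port.
A \emph{step} is a crossing followed by a run, and a \emph{route} is a concatenation of steps.
Since each port belongs to only one bridge or loop, crossings and runs alternate along any reduced path between ports.

\begin{definition}[Blocks]\label{def:blocks}
A \emph{block} is a route of one of the following two kinds.
\begin{enumerate}
\item An \emph{ordinary block} is a single step whose crossing is not a positive power of the loop.
\item An \emph{excursion} begins with $c^m$ for some $m>0$.
It follows the computation path through $J\ge0$ runs and the bridges after them, and then makes a run that differs from the next segment of the computation path.
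From that run on, it continues exactly as long as its runs end at singular ports.
\end{enumerate}
\end{definition}

Singular ports lie on cycles of types $2,5,6$, and their bridges lead back to types $1,4,5$ respectively.
So an excursion has at most $J+3$ steps.
The port $o$ is not singular, and no segment of the computation path ends there.
It follows that every route ending at $o$ is a concatenation of blocks.
The same is true of every route that avoids the loop.

\begin{proposition}[Blocks return to cones]\label{prop:blocks}
Let $A$ be the matrix of a block from $\mathsf p$ to $\mathsf p'$, and let $\Pi$ be the product of the norms of the matrices of its runs.
For all $u\in\Omega_{\mathsf p}(\delta)$,
$$Au\in\Omega_{\mathsf p'}(2\delta)\quad\text{and}\quad\norm{Au}\gtrsim\theta\,\Pi\,\norm u,$$
where
$$\theta=\begin{cases}
1&\text{if the block begins with a bridge},\\
B^{4|m|}&\text{if it begins with }c^m,\ m<0,\\
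\max\{1,B^m/\Lambda_{J+1}\}&\text{if it is an excursion.}
\end{cases}$$
\end{proposition}

The proof keeps track of leading terms.
A real number \emph{has class $w>0$} if it equals $wB^k(1+O(\epsilon))$ for some $k\in\Z$.
It is \emph{odd} if its absolute value is $\asymp\epsilon B^k$ for some $k\in\Z$.
Only the classes in $W\cup\{1\}$ will occur.
An odd number is either $O(\epsilon)$ or $\gtrsim\epsilon^{-1}$ in absolute value.
An odd number and a number with a class differ in size by a factor $\gtrsim\epsilon^{-1}$, so their sum has the size and the kind of the larger one.
The matrix of a run preserves the kind of each coordinate.

\begin{proof}
We may assume that $\norm u=1$.
For the matrix $a^n$ of any run and any vector $v$,
\begin{equation}\label{eq:run}
\norm{a^nv}\ge\norm{a^n}\mu(v).
\end{equation}

Step 1: Ordinary blocks.
If the crossing is a bridge, it takes $u$ to a balanced vector of norm $\asymp1$, by the definition of $\Omega_{\mathsf p}(\delta)$.
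If it is $c^m$ with $m<0$, then \eqref{eq:c} and \eqref{eq:forms} give $c^mu=B^{4|m|}\omega\,(f_3+O(\epsilon))$ with $|\omega|\asymp1$, which is also balanced.
A run takes a balanced vector near $e_1$ or $e_3$, and these points are always safe.
Together with \eqref{eq:run}, this proves the proposition for ordinary blocks.

\medskip

Step 2: Following the computation.
Now consider an excursion.
By \eqref{eq:c} and \eqref{eq:forms},
$$c^mu=\kappa\,(v^{(0)}+\eta),\qquad|\kappa|\asymp\epsilon^{-1}B^m,\qquad\eta=-\epsilon B^{-m}(f_2+O(\epsilon)).$$
Just before the excursion leaves the computation path, our vector is $\kappa v$, where
$$v=(x,y,z)=v^{(J)}+h_J\eta .$$
By Lemma \ref{lem:errors}, $h_J\eta$ is balanced and has norm $\asymp\epsilon B^{-m}\Lambda_J$.
Its first and third coordinates are thus odd, whereas those of $v^{(J)}$ have class $1$ by \eqref{eq:true}.
There is no cancellation, so
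$$\mu(\kappa v)\gtrsim|\kappa|\max\{\epsilon B^{-m}\Lambda_J,\ \norm{b_J}^{-1}\}\gtrsim\theta\Lambda_J .$$
In view of \eqref{eq:run}, it remains to prove two things about the at most three remaining runs:
\begin{itemize}
\item[(a)] the last run ends near a safe point;
\item[(b)] each earlier run $a^n$, together with the bridge after it, multiplies $\mu$ by a factor $\gtrsim\norm{a^n}$.
\end{itemize}
As soon as some run ends near a safe point, (a) and (b) for that run and all later ones follow from \eqref{eq:run} and Step 1.
If $\norm{h_J\eta}\gtrsim\epsilon^{-1}$, then $v$ is balanced and this happens at once.
Otherwise $\norm{h_J\eta}=O(\epsilon)$, which we assume from now on.
We also discard the scalar $\kappa$.

\medskip

Step 3: Leaving the computation.
We have $x=O(\epsilon)$ and $y=1+O(\epsilon)$, and $x$ is either odd or equal to $\norm{b_J}^{-1}(1+O(\epsilon))$.
On a cycle of nondegenerate type, $z=1+O(\epsilon)$.
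On a cycle of degenerate type, $|z|\asymp|x|$, and $z$ is odd or has class $1$.

The next run has exponent $n\ne0,n_J$.
Write $a^nv=(X,y,Z)$.
Because $n\ne n_J$, either $X=O(\epsilon)$ or $|X|\gtrsim\epsilon^{-1}$.
If $n>0$, then $Z=O(\epsilon)$ and the run ends near $e_1$ or $e_2$.
If $n<0$, then $X=O(\epsilon)$.
In that case the run ends near $e_3$ for a nondegenerate type, and near $e_2$, $e_3$ or $(0,1,1)$ for a degenerate type.
So it ends near a safe point, unless it ends at a singular port with $X,Z=O(\epsilon)$.

In this remaining case the type is degenerate.
Hence $|x|\asymp|z|$, and one of $|X|,|Z|$ exceeds the other by a factor $\gtrsim B^2$.
By Lemma \ref{lem:rows}(3), the bridge takes $(X,y,Z)$ to
\begin{equation}\label{eq:retreat}
(1+O(\epsilon),\ 1+O(\epsilon),\ z'),\qquad z'=O(\epsilon),
\end{equation}
where $z'=\frac12(X+Z)$ for types $2,5$ and $z'=\frac45X+\frac15Z$ for type $6$.
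Thus $|z'|\asymp\max\{|X|,|Z|\}\ge\norm{a^n}\mu(v)$, which is (b) for this run.
Furthermore $z'$ is odd or has class $\frac12$ if we came from type $2$ or $5$.
It is odd or has class $\frac15$ or $\frac45$ if we came from type $6$.

\medskip

Step 4: Retreating.
Consider a run $a^n$ applied to a vector of the form \eqref{eq:retreat}, where $z'$ is odd or has class $w\in W$.
If $n>0$, it ends near $e_1$.
If $n<0$, it ends at $(X',1+O(\epsilon),Z')$, where $X'=O(\epsilon)$ has class $1$ and $Z'=\norm{a^n}z'$.
This vector is near $e_2$, $e_3$ or $(0,1,w)$.
Again the run ends near a safe point, unless it ends at a singular port with $Z'=O(\epsilon)$.

After Step 3 we are on a cycle of type $1$, $4$ or $5$, and only type $5$ has singular ports.
So in the exceptional case we came from type $6$, and $Z'$ is odd or has class $\frac15$ or $\frac45$.
The bridge now yields another vector of the form \eqref{eq:retreat}, with third coordinate $z''=\frac12(X'+Z')$.
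Either one summand dominates, or both are positive and involve the same power of $B$.
Hence $|z''|\gtrsim|Z'|$, which is (b) for this run, and $z''$ is odd or has its class in
$$\{\tfrac12,\ \tfrac1{10},\ \tfrac25,\ \tfrac35,\ \tfrac9{10}\}\subset W .$$
The first paragraph of this step applies to the next run.
That run lies on a cycle of type $4$, which has no singular ports, so it ends near a safe point.
This proves (a).
\end{proof}

\section{Halting and the Anosov condition}

We can now prove that the Anosov condition in dimension three encodes the halting problem.
Recall the complete recursively enumerable set $\cH$ from Lemma \ref{lem:collatz}.

\begin{theorem}[The Anosov condition is undecidable in $\SL(3,\Q)$]\label{thm:main}
The representations $\rho_N\colon F\to\SL(3,\Z[1/30])$ of Section \ref{sec:graph} are computable from the input $N$ and have the following properties.
\begin{enumerate}
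\item Every $\rho_N$ is a quasi-isometric embedding, with constants independent of $N$. In particular it is discrete and faithful.
\item The image of $\rho_N$ is Zariski dense, and its nontrivial elements are loxodromic.
\item If $N\in\cH$, then $\rho_N$ is Anosov.
\item If $N\notin\cH$, then $\gap\circ\rho_N$ is bounded on an infinite subset of $F$, so $\rho_N$ is not Anosov.
\end{enumerate}
Consequently no algorithm decides whether a representation of $F$ into $\SL(3,\Q)$ is Anosov, even under the promise that it is a quasi-isometric embedding satisfying (2).
\end{theorem}

\begin{remark}
Because $\rho_N$ is faithful, it is equally impossible to decide whether a finite subset of $\SL(3,\Q)$ generates an Anosov subgroup.
By (4), the same goes for the weaker condition that the gap tends to infinity along the group.
Everything in the construction except $N$ is a finite amount of fixed data, so the reduction does not require us to compute $\epsilon$.
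\end{remark}

\begin{proof}
Represent $\gamma\in F\setminus\{1\}$ by a reduced closed path at $o$.
If it begins with a run, precede it by the loop.
If it ends with the loop, follow it by one circuit of the cycle at level $1$.
This changes lengths by a bounded amount and singular values by a bounded factor, uniformly in $N$.
So for (1) and (3) it suffices to treat routes from $o$ to $o$, which are concatenations of blocks.

For such a route let $A$ be its matrix, $K$ its number of steps, and $L$ its number of cycle and loop edges.
Then $K\le L$, and $L$ is comparable to word length.
Proposition \ref{prop:blocks} can be applied to the blocks in succession, starting from $e_1\in\Omega_o(\delta)$.

\medskip

Step 1: Undistortion.
The matrix of a run satisfies $\norm{a^n}/|\det a^n|^{1/3}\ge B^{|n|}$.
Since $\det c=B^{-3}$, a block that begins with $c^m$ satisfies $\theta/|\det c^m|^{1/3}\ge B^{|m|}$, for either sign of $m$.
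The determinants of the bridges are fixed.
Hence
$$\frac{\norm A}{|\det A|^{1/3}}\ge C^{-K}B^L\ge B^{L/2},$$
where $C$ is independent of $\epsilon$ and $N$, and we have taken $B\ge C^2$.
This proves (1).

\medskip

Step 2: Eigenvalues.
By Proposition \ref{prop:blocks} and connectedness, a block maps each of the four cones of $\Omega_{\mathsf p}(\delta)$ into one of the four cones of $\Omega_{\mathsf p'}(2\delta)$.
By Lemma \ref{lem:cones}, the matrix of a concatenation of $b$ blocks has
\begin{equation}\label{eq:blocks}
\gap\ge C^{-1}\tau^{-b}
\end{equation}
for some $C>0$ and $\tau<1$.

Represent a nontrivial conjugacy class of $F$ by a cyclically reduced closed path.
If the path stays in one cycle or in the loop, its matrix is loxodromic by construction.
Otherwise we can read it as a closed route, based at $o$ if it uses the loop.
It is then a concatenation of blocks.
Applying \eqref{eq:blocks} to its powers shows that the moduli of its two largest eigenvalues have ratio at least $\tau^{-1}$.
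The same holds for the inverse, so the matrix is loxodromic.

The cycle at level $1$ gives a diagonal loxodromic element of the image, while no eigenvector of $c$ has a zero coordinate.
So nontrivial powers of these two elements have no common invariant line or plane, even over $\C$.
The identity component of the Zariski closure is therefore irreducible, and so is either $\SL_3$ or conjugate to $\mathrm{SO}_3$.
The image of the loop has eigenvalues $B^2,B,B^{-3}$, which rules out $\mathrm{SO}_3$.
This proves (2).

\medskip

Step 3: Finite computations.
Suppose that $N\in\cH$.
In this step the positive constants $C_1,C_2,\dots$ may depend on $N$ and $\epsilon$.
The computation path is finite, so the number of steps in a block is bounded.
By \eqref{eq:blocks},
\begin{equation}\label{eq:many}
\log\gap(A)\ge K/C_1-C_1 .
\end{equation}

The numbers $\Lambda_{J+1}$ are also bounded.
Hence $\theta\ge\norm{c^m}/C_2$ for every block that begins with $c^m$.
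Let $\Pi^*$ be the product of the norms of all runs and all powers of the loop in the route.
Then $\Pi^*\ge B^L$, and Proposition \ref{prop:blocks} gives $\norm A\ge C_3^{-K}\Pi^*$.
The middle eigenvalues of $a$ and $c$ equal $1$, so $\norm{\wedge^2a^n}=\norm{a^n}$ and $\norm{\wedge^2c^m}\le C_4\norm{c^m}$.
Thus $\norm{\wedge^2A}\le C_5^K\,\Pi^*$, and
\begin{equation}\label{eq:long}
\log\gap(A)\ge L\log B-C_6K .
\end{equation}
Adding $C_1C_6$ times \eqref{eq:many} to \eqref{eq:long} eliminates $K$ and gives
$$(1+C_1C_6)\log\gap(A)\ge L\log B-C_1^2C_6 .$$
This proves (3).

\medskip

Step 4: Infinite computations.
Suppose that $N\notin\cH$.
For $J\ge1$ choose $m$ with $B^m=\Lambda_J$, and put $A_J=h_Jc^m$.
This matrix takes the eigenbasis $v^{(0)}$, $v^{(0)}+\epsilon f_2$, $f_3$ of $c$ to
$$\Lambda_Jv^{(J)},\qquad v^{(J)}+\epsilon h_Jf_2,\qquad\Lambda_J^{-4}h_Jf_3 .$$
By \eqref{eq:true} and Lemma \ref{lem:errors}, all three vectors have norm $O(\Lambda_J)$.
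The exterior product of the first two is $\epsilon\Lambda_J\,v^{(J)}\wedge h_Jf_2$.
It has norm $\asymp\epsilon\Lambda_J^2$, because $v^{(J)}$ has norm $\asymp1$ and first coordinate $O(\epsilon)$, while $h_Jf_2$ is balanced and has norm $\asymp\Lambda_J$.
As $\epsilon$ is fixed, $\gap(A_J)$ is bounded independently of $J$.

For infinitely many $J$ the path defining $A_J$ ends at level $1$, and we can close it up at $o$ with fewer than $M$ further cycle edges.
The resulting paths are reduced, their lengths tend to infinity, and their gaps remain bounded.
This proves (4).
\end{proof}

\section{Consequences for the algorithm}

An algorithm that halts exactly on Anosov input cannot come with an estimate of its running time.
Nor can the Anosov constants be estimated in advance.

\begin{corollary}[No computable bounds]\label{cor:bounds}
\leavevmode
\begin{enumerate}
\item If an algorithm halts exactly on the Anosov representations $F\to\SL(3,\Q)$, then its running time on those representations is not bounded by any computable function of the size of the matrices.
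\item There is no computable function $\psi$ with positive integer values such that every Anosov $\rho_N$ satisfies $\log\gap(\rho_N(\gamma))\ge|\gamma|/\psi(N)-\psi(N)$ for all $\gamma\in F$.
\end{enumerate}
\end{corollary}

\begin{proof}
A bound as in (1) would decide $\cH$.
Given $\psi$ as in (2), we could recognize the inputs $N\notin\cH$ by searching for an element $\gamma$ that violates the inequality.
Since $\cH$ is recursively enumerable, this too would decide $\cH$.
\end{proof}

In particular, the length of the words that the algorithms of \cite{KLP25,Rie25,Rie24} must examine before they succeed has no computable bound.

\medskip

Next we compare dimensions.

\begin{corollary}[Decidability by dimension]\label{cor:dimension}
The projective Anosov condition for representations $F\to\SL(d,\Q)$, where $d\geq2$ is fixed, is decidable if and only if $d=2$.
The Borel Anosov condition is undecidable for $d=3$ and for every $d\ge5$.
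\end{corollary}

\begin{proof}
The case $d=2$ follows from classical facts.
Anosov representations are recognized by searching for a strictly invariant family of multicones with rational endpoints \cite{ABY10}.
If a representation is not Anosov, then some nontrivial element has trace in $[-2,2]$, and we can search for that element.
Indeed, in the absence of such an element the representation is faithful and purely hyperbolic, hence discrete \cite{Bea83}, and a finitely generated Fuchsian group without parabolics is convex cocompact.

For $d\ge3$, add a trivial summand of dimension $d-3$ to $\rho_N$.
The gap of the sum is $\sigma_1/\max\{\sigma_2,1\}$ when $d>3$, where the $\sigma_i$ refer to $\rho_N$.
Since $\sigma_1^3\ge(\sigma_1/\sigma_2)^2$, this lies between $(\sigma_1/\sigma_2)^{2/3}$ and $\sigma_1/\sigma_2$.
So the sum is projective Anosov exactly when $\rho_N$ is Anosov.

For the Borel condition, note that the generators of $\rho_N$ are bounded uniformly in $N$.
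Taking high powers of the generators of a Schottky group, choose $\alpha\colon F\to\SL(2,\Q)$ with $\norm{\alpha(\gamma)}\ge C^{-1}t^{|\gamma|}$, where $t$ is much larger than the norms of the generators of all $\rho_N$ and of their inverses.
Choose $\alpha'$ dominating $\alpha$ and the $\rho_N$ in the same way.
Use $\rho_N\oplus\Sym^{d-4}\alpha$ for odd $d\ge5$, use $\rho_N\otimes\alpha$ for $d=6$, and use $(\rho_N\otimes\alpha)\oplus\Sym^{d-7}\alpha'$ for even $d\ge8$.
In each case, for long words and up to bounded factors, the ratios of consecutive singular values consist of the two ratios of $\rho_N$ and of ratios that grow exponentially for every $N$.
\end{proof}

Finally, the undecidability is already visible in the limit set of a single Anosov group.
Recall that an Anosov representation into $\SL(3,\R)$ has boundary maps to lines and to planes in $\R^3$.
The line at one boundary point is transverse to the plane at any other, and attracting fixed points go to attracting lines and planes.
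The limit planes are the accumulation points, as $|\gamma|\to\infty$, of the planes spanned by the two singular directions that $\rho(\gamma)$ expands least \cite{BPS19}.

\begin{corollary}[An undecidable limit set]\label{cor:limit set}
There is an Anosov subgroup of $\SL(3,\Q)$ such that no algorithm decides whether a given rational line in $\R\mathbb P^2$ meets its limit set.
\end{corollary}

\begin{proof}
Let $F_0<F$ be the fundamental group of $\cG$ with the loop removed.
The restriction $\rho$ of $\rho_N$ to $F_0$ is independent of $N$.
It is Anosov, because $\cH$ is nonempty and $F_0$ is a free factor.
We claim that the rational vector $v^{(0)}$ belonging to $N$ lies in a limit plane of $\rho$ if and only if $N\notin\cH$.

If $N\in\cH$, then $\rho_N$ is Anosov and $v^{(0)}$ spans the limit line at the attracting fixed point of the loop.
That point is not in $\partial F_0$, so $v^{(0)}$ lies in no limit plane of $\rho$.

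If $N\notin\cH$, close up initial segments of the computation path at level $1$.
This gives elements of $F_0$ whose matrices have norms tending to infinity, by Lemma \ref{lem:errors}, and keep $v^{(0)}$ bounded, by \eqref{eq:true}.
The angle between $v^{(0)}$ and their least expanded planes tends to zero.
So $v^{(0)}$ lies in a limit plane, which proves the claim.

The image of the contragredient of $\rho$ is the required subgroup.
\end{proof}

\begin{thebibliography}{DFWZ23}

\bibitem[ABY10]{ABY10} A. Avila, J. Bochi and J.-C. Yoccoz, \emph{Uniformly hyperbolic finite-valued $\SL(2,\R)$-cocycles}, Comment. Math. Helv. \textbf{85} (2010), 813--884.

\bibitem[Bea83]{Bea83} A. F. Beardon, \emph{The geometry of discrete groups}, Graduate Texts in Mathematics 91, Springer, 1983.

\bibitem[Ben73]{Ben73} C. H. Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. \textbf{17} (1973), 525--532.

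\bibitem[Bir57]{Bir57} G. Birkhoff, \emph{Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. \textbf{85} (1957), 219--227.

\bibitem[BG09]{BG09} J. Bochi and N. Gourmelon, \emph{Some characterizations of domination}, Math. Z. \textbf{263} (2009), 221--231.

\bibitem[BPS19]{BPS19} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. \textbf{21} (2019), 3343--3414.

\bibitem[BK24]{BK24} E. Breuillard and G. Kocharyan, \emph{Undecidability of the stabilizer and zero-in-the-corner problems for matrix groups}, arXiv:2403.14875.

\bibitem[BW01]{BW01} M. R. Bridson and D. T. Wise, \emph{Malnormality is undecidable in hyperbolic groups}, Israel J. Math. \textbf{124} (2001), 313--316.

\bibitem[CT20]{CT20} R. Canary and K. Tsouvalas, \emph{Topological restrictions on Anosov representations}, J. Topol. \textbf{13} (2020), 1497--1520.

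\bibitem[CLP25]{CLP25} L. Carvajales, P. Lessa and R. Potrie, \emph{Quasi-isometric free group representations into $\SL_3(\R)$}, Ann. H. Lebesgue \textbf{8} (2025), 965--994.

\bibitem[Con72]{Con72} J. H. Conway, \emph{Unpredictable iterations}, Proceedings of the 1972 Number Theory Conference, Univ. Colorado, Boulder, 1972, 49--52.

\bibitem[DFWZ23]{DFWZ23} S. Douba, B. Fl\'echelles, T. Weisman and F. Zhu, \emph{Cubulated hyperbolic groups admit Anosov representations}, arXiv:2309.03695.

\bibitem[Dub93]{Dub93} S. Dube, \emph{Undecidable problems in fractal geometry}, Complex Systems \textbf{7} (1993), 423--444.

\bibitem[GM91]{GM91} J. Gilman and B. Maskit, \emph{An algorithm for $2$-generator Fuchsian groups}, Michigan Math. J. \textbf{38} (1991), 13--32.

\bibitem[GW12]{GW12} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. \textbf{190} (2012), 357--438.

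\bibitem[Kap16]{Kap16} M. Kapovich, \emph{Discreteness is undecidable}, Internat. J. Algebra Comput. \textbf{26} (2016), 467--472.

\bibitem[Kap23]{Kap23} M. Kapovich, \emph{Geometric algorithms for discreteness and faithfulness}, Contemp. Math. \textbf{783} (2023), 87--112.

\bibitem[KLP17]{KLP17} M. Kapovich, B. Leeb and J. Porti, \emph{Anosov subgroups: dynamical and geometric characterizations}, Eur. J. Math. \textbf{3} (2017), 808--898.

\bibitem[KLP18]{KLP18} M. Kapovich, B. Leeb and J. Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and euclidean buildings}, Geom. Topol. \textbf{22} (2018), 3827--3923.

\bibitem[KLP25]{KLP25} M. Kapovich, B. Leeb and J. Porti, \emph{Morse actions of discrete groups on symmetric spaces: local-to-global principle}, Geom. Topol. \textbf{29} (2025), 2343--2390.

\bibitem[Kaz26]{Kaz26} I. Kazachkov, \emph{The membership problem for right-angled Artin groups and mapping class groups}, arXiv:2611.37215.

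\bibitem[Lab06]{Lab06} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. \textbf{165} (2006), 51--114.

\bibitem[Min67]{Min67} M. L. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem[Mor96]{Mor96} K. Morita, \emph{Universality of a reversible two-counter machine}, Theoret. Comput. Sci. \textbf{168} (1996), 303--320.

\bibitem[Rie24]{Rie24} J. M. Riestenberg, \emph{Certifying Anosov representations}, arXiv:2409.08015.

\bibitem[Rie25]{Rie25} J. M. Riestenberg, \emph{A quantified local-to-global principle for Morse quasigeodesics}, Groups Geom. Dyn. \textbf{19} (2025), 37--107.

\bibitem[YZ26]{YZ26} J. Yang and X. Zhang, \emph{Undecidability of free generation by two integral matrices}, arXiv:2612.10525.

\end{thebibliography}

\end{document}
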